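\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\RUMD}{\mathit{RUMD}}
\newcommand{\UMD}{\mathit{UMD}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{Random unconditional constants of Walsh-Paley martingales\\
with values in finite-dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} By John's theorem, the UMD-constant of a $d$-dimensional normed space is at most $\sqrt d$. We show that the exponent $1/2$ is optimal. In explicit $d$-dimensional Banach lattices even the random unconditional constant of Walsh-Paley martingales is at least
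\[ \sqrt d\,\exp\big(-C\sqrt{\log d\,\log\log d}\,\big). \]
Conversely, the UMD-constant of every $d$-dimensional Banach lattice is at most $C\sqrt d\exp(-c\sqrt{\log d})$. For $p$-convex and $q$-concave lattices the optimal exponent is $\frac12(\frac1p-\frac1q)$. The Hilbert transform has the same optimal exponents.

\medskip
\noindent 2020 Mathematics Subject Classification: 46B07, 46B09, 46B42, 60G42

\setcounter{section}{-1}
\section{Introduction}

For a Banach space $X$ let $\UMD_n(X)$ be the least $c$ such that
\[ \max_{\eps_k=\pm1}\Big\|\sum_1^n\eps_k(M_k-M_{k-1})\Big\|_{L_2^X}\le c\,\|M_n\|_{L_2^X} \]
for all $X$-valued Walsh-Paley martingales $\{M_k\}_0^n$ with $M_0=0$. Then $\UMD(X):=\sup_n\UMD_n(X)$ is the usual UMD-constant (see \cite{HNVW}, Chapter 4). Replacing the maximum over the signs by the quadratic mean gives the random unconditional constant $\RUMD_n(X)$ studied by Geiss \cite{G} (cf.\ Garling \cite{Ga}). If $\dim X=d$, the triangle inequality and John's theorem give
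\begin{equation}\label{triv}
\RUMD_n(X)\le\UMD_n(X)\le\min(2n,\sqrt d).
\end{equation}
It is shown in \cite{G} that the growth $\RUMD_n(X)\asymp n$ occurs exactly when $X$ is not K-convex. We ask how close one can come to the other bound in (\ref{triv}), that is, how large these constants can be in a given dimension.

Most known examples say little about this. The extremal martingale of \cite{G} lives in $\ell_1^{2^n}$. The dimension is also exponential in the length of the martingale for Bourgain's superreflexive lattices \cite{B1}, for the spaces of Lorist and van Neerven \cite{L-N} which separate the UMD-constant from the norm of the Hilbert transform, and for the spaces with which van Neerven \cite{N} showed that bounded random constants do not imply UMD. All of these give powers of $\log d$. Polynomial growth was found by Qiu \cite{Q}. His iterated lattices of dimension $d=4^k$ have UMD-constant at least $(3/2)^k=d^{\,0.292\ldots}$, and he notes the upper bound $\sqrt d$. For the Hilbert transform the exponent $1/3$ can be read off from Bourgain's sums of sines \cite{B2}. We know of no larger exponents in the literature.

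After a combinatorial construction in Section 2 we prove that (\ref{triv}) has the right exponents in the whole range of $n$ and $d$ (see Theorem \ref{lower}):
\[ \sup_{\dim X\le d}\RUMD_n(X)=\min(n,\sqrt d)^{\,1-o(1)}\qquad\mbox{as}\quad\min(n,\sqrt d)\to\infty. \]
So almost linear growth in $n$ is already possible in dimension $n^2$. The examples are lattices. In this class the term $o(1)$ cannot be removed, and we nearly determine it (see Theorem \ref{upper} and Corollary \ref{both}):
\[ \sup_{X\ {\rm lattice},\ \dim X\le d}\UMD(X)=\sqrt d\;\exp\big(-(\log d)^{1/2+o(1)}\big). \]
For the $p$-convex and $q$-concave lattices of dimension at most $d$, where $1<p<q<\infty$, we obtain (see Theorem \ref{pq})
\[ \sup_X\RUMD_n(X)=\min(n,\sqrt d)^{\,\frac1p-\frac1q+o(1)}. \]
This is the rate of Bourgain's example (cf.\ \cite{G}, Theorem 5.3), with the exponential dimension reduced to $n^2$. The last section transfers the exponents to the Hilbert transform (see Theorem \ref{hilb}).

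As in \cite{Q} (Section 3), we reveal the variables in a nested order and take a separate conditional expectation in each coordinate. The new step is to let a coordinate record only a short label of the past. These labels come from evaluating polynomials twice, in the manner of Reed and Solomon \cite{R-S}.

\section{Preliminaries}

The scalar field $\K$ is real or complex, $B_X$ is the closed unit ball of $X$, and $X'$ is its dual. The letters $C,c$ denote positive absolute constants which may change from line to line. We put
\[ \psi(m):=(\log m\,\log\log m)^{1/2}\qquad(m\ge3). \]
The cube $\Omega_n=\{-1,1\}^n$ carries the uniform probability, and $\cF_k$ is generated by the first $k$ coordinates. A function $M$ on $\Omega_n$ determines the Walsh-Paley martingale $M_k=\E(M|\cF_k)$ with differences $dM_k=M_k-M_{k-1}$. The average over $\eps\in\{-1,1\}^n$ is written $\E_\eps$. The arguments behind (\ref{triv}) bound the norm of $M\mapsto\sum_1^n\eps_kdM_k$ on all of $L_2^X(\Omega_n)$, not only on functions of mean zero.

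A finite-dimensional Banach lattice is a space $\K^\Gamma$, with $\Gamma$ finite, in which $|x|\le|y|$ implies $\|x\|\le\|y\|$. Its dual is again a lattice under the pairing $\langle x,y\rangle=\sum_\gamma x(\gamma)y(\gamma)$. The indicator of $A\subset\Gamma$ is $\chi_A$.

In Section 4 we use the conditional Shannon entropy $\Ent(U|\cG)$ of a random variable $U$ on a finite probability space. It decreases as $\cG$ increases, and it lies between $0$ and the logarithm of the number of values of $U$. Pinsker's inequality says that $\|\mu-\mu'\|_1^2$ is at most twice the relative entropy of the probability $\mu$ with respect to $\mu'$ (see \cite{C-T}). We need two standard consequences.

\begin{lemma}\label{ent}
(1) If $1=\alpha_0,\alpha_1,\dots,\alpha_R$ is a martingale with values in $[0,K]$, then
\[ \sum_1^R\E|\alpha_i-\alpha_{i-1}|\le(2R\log K)^{1/2}. \]
(2) If $\cG\subset\cH$ and $\alpha$ is $\cH$-measurable with values in $[0,K]$, then
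\[ \E\big|\E(\alpha|\cG,U)-\E(\alpha|\cG)\big|\le K\big(\Ent(U|\cG)-\Ent(U|\cH)\big)^{1/2}. \]
\end{lemma}

\begin{pf}
(1) Apply Pinsker's inequality to the density $\alpha_i/\alpha_{i-1}$ on each atom at time $i-1$ where $\alpha_{i-1}>0$, and average with the weight $\alpha_{i-1}$. This gives
\[ (\E|\alpha_i-\alpha_{i-1}|)^2\le2\,\E(\alpha_i\log\alpha_i-\alpha_{i-1}\log\alpha_{i-1}). \]
The right-hand sides add up to at most $2\log K$, and the Cauchy-Schwarz inequality yields (1).

(2) Let $\mu$ and $\mu'$ be the conditional distributions on $\cH$ given $(\cG,U)$ and given $\cG$. The difference of the entropies is the mean relative entropy of $\mu$ with respect to $\mu'$. The two conditional means of $\alpha$ differ by at most $\frac K2\|\mu-\mu'\|_1$. Now use the inequalities of Pinsker and Jensen.
\end{pf}

\section{Labelled trees}

Fix integers $h,s\ge1$ and put $w=2^s$. Let $\F=\{b_0,\dots,b_{w-1}\}$ be the field with $w$ elements, ordered by the index. Let $\F_*$ be an extension field of degree $h$ with a fixed basis over $\F$. Each $\xi\in\F_*$ then has coordinates $\xi^{(0)},\dots,\xi^{(h-1)}\in\F$.

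A {\it node} is a sequence $u=(a_1,\dots,a_i)\in\F^i$ with $0\le i\le h$, and $u|l$ is its initial segment of length $l$. The nodes of length $h$ are the {\it leaves}, and the others are {\it inner} nodes. For $i\ge1$ the {\it elder siblings} of $u$ are the nodes $(a_1,\dots,a_{i-1},b)$ with $b<a_i$. Let $T$ be the set of nodes of positive length, and set
\[ L:=w^h,\qquad N:=\#T\le2L,\qquad D:=2h^{2h+1}w^3. \]
There are fewer than $L=\#\F_*$ inner nodes, so we may assign distinct points $\xi_v\in\F_*$ to the inner nodes $v$.

Let $z:T\to\F_2$ be any function. For $u=(a_1,\dots,a_i)\in T$ and for an inner node $v$ of length $l$ define
\begin{align*}
P_u^z(t)&:=\sum_{\nu:\ b_\nu<a_i}z(a_1,\dots,a_{i-1},b_\nu)\,t^\nu\ \in\F_2[t],\\
Q_v^z(t)&:=\sum_{i=1}^l\sum_{\nu=0}^{h-1}\big(P^z_{v|i}(\xi_v)\big)^{(\nu)}\,t^{(i-1)h+\nu}\ \in\F[t].
\end{align*}
Both polynomials are additive in $z$, and they have the following properties.
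\begin{itemize}
\item[(a)] $\deg P_u^z<w$, and $P_u^z=0$ if and only if $z$ vanishes on all elder siblings of $u$.
\item[(b)] $\deg Q_v^z<h^2$, and $Q_v^z\ne0$ as soon as $P^z_{v|i}(\xi_v)\neq0$ for one $i$.
\end{itemize}
The second part of (b) holds because different values of $i$ use different powers of $t$. To a leaf $j=(a_1,\dots,a_h)$ we attach the two labels
\[ \lambda_j(z):=\big(Q^z_{j|i-1}(a_i)\big)_{i=1}^h\in\F^h
\qquad\mbox{and}\qquad
\pi_j(z):=\big(z(j|i)\big)_{i=1}^h\in\F_2^h. \]
They are additive in $z$ as well. We write ${\bf1}=(1,\dots,1)\in\F_2^h$. All our lower estimates rest on the next lemma.

\begin{lemma}\label{count}
For every $z$ there are at most $D$ leaves $j$ with $\lambda_j(z)=0$ and $\pi_j(z)={\bf1}$.
\end{lemma}

\begin{pf}
Let $j$ be such a leaf. If $P^z_{j|i}=0$, then (a) and $z(j|i)=1$ show that $j|i$ is the first child of $j|i-1$ on which $z$ equals $1$. Hence at most one of our leaves has $P^z_{j|i}=0$ for all $i$.

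For any other leaf let $i$ be the least index with $P^z_{j|i}\ne0$. By the same observation, $j|i-1$ is determined by $z$ and $i$. Thus there are at most $hw$ possibilities for the node $u=j|i$. We fix $u$ and count our leaves which extend it.

Call an inner node $v$ extending $u$ (possibly $v=u$) {\it exceptional} if $P_u^z(\xi_v)=0$. Since $P^z_u\ne0$ and the points $\xi_v$ are distinct, (a) leaves at most $w-1$ exceptional nodes. If $v$ extends $u$ and is not exceptional, then by (b) the polynomial $Q_v^z$ has fewer than $h^2$ roots. The condition $\lambda_j(z)=0$ forces the letter of $j$ following $v$ to be one of these roots.

Consequently, at most $h^{2h}$ of the leaves in question pass through no exceptional node. Each remaining one is specified by its longest exceptional initial segment (at most $w-1$ choices), by the next letter ($w$ choices), and by the later letters (at most $h^{2h}$ choices). So at most $w^2h^{2h}$ of our leaves extend $u$. The total is at most $1+hw\cdot w^2h^{2h}\le D$.
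\end{pf}

Put $\Gamma:=\F^h\times\F^h\times\F_2^h$, so that $\#\Gamma=2^hL^2$, and consider the subsets
\begin{align*}
A(z)&:=\{(j,\lambda_j(z),\pi_j(z)):\ j\mbox{ a leaf}\},\\
B(z)&:=\{(j,\lambda_j(z),\pi_j(z)+{\bf1}):\ j\mbox{ a leaf}\}.
\end{align*}
Each has $L$ elements. By additivity, Lemma \ref{count} applied to $z+z'$ gives
\begin{equation}\label{cross}
\#\big(A(z)\cap B(z')\big)\le D\qquad\mbox{for all } z,z'.
\end{equation}
It remains to choose the parameters.

\begin{lemma}\label{par}
For every sufficiently large real $m$ one can choose $h$ and $s$ such that
\[ N\le m,\qquad\#\Gamma\le m^2,\qquad L\ge m\,e^{-C\psi(m)},\qquad 2^hD\le e^{C\psi(m)}. \]
\end{lemma}

\begin{pf}
Take $h=\lfloor(\log m/\log\log m)^{1/2}\rfloor$ and $s=\lfloor h^{-1}\log_2m\rfloor-1$. Then $4^{-h}m\le L\le2^{-h}m$, which gives the first two inequalities. The other two follow from $h\le\psi(m)$, $h\log h\le\psi(m)$ and $\log w\le h^{-1}\log m\le2\psi(m)$.
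\end{pf}

\section{Lower estimates}

We order $T$ as follows. A node $u$ precedes $u'$ if it properly extends $u'$, or if it has the smaller letter at the first place where the two differ. Let $u_1,\dots,u_N$ be the resulting enumeration. We identify $z$ with the point $((-1)^{z(u_k)})_{k=1}^N$ of $\Omega_N$. The function
\[ f:\Omega_N\to\K^\Gamma,\qquad f(z):=\chi_{A(z)}, \]
generates a Walsh-Paley martingale $\{f_k\}_0^N$. For $\gamma=(j,\lambda,\pi)\in\Gamma$ let $k(\gamma)$ be the position of the leaf $j$ in the enumeration.

\begin{lemma}\label{diag}
For all $z$ and $\gamma$, and with $k=k(\gamma)$,
\[ |df_k(z)(\gamma)|=f_{k-1}(z)(\gamma)\ge2^{-h}\chi_{B(z)}(\gamma). \]
\end{lemma}

\begin{pf}
We have
\[ f(z)(\gamma)=1_{\{\lambda_j(z)=\lambda\}}\prod_{i=1}^h1_{\{z(j|i)=\pi_i\}}. \]
The label $\lambda_j$ only involves elder siblings of the nodes $j|i$. These all precede $j$, so the first factor is $\cF_{k-1}$-measurable. On the other hand $j|h=u_k$, and $j|1,\dots,j|h-1$ come later. Therefore
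\[ f_{k-1}(z)(\gamma)=2^{-h}1_{\{\lambda_j(z)=\lambda\}}
\quad\mbox{and}\quad
f_k(z)(\gamma)=2^{1-h}1_{\{\lambda_j(z)=\lambda\}}1_{\{z(j)=\pi_h\}}. \]
This proves the equality. The inequality holds because $\gamma\in B(z)$ implies $\lambda_j(z)=\lambda$.
\end{pf}

\begin{lemma}\label{mart}
Let $X=\K^\Gamma$ be a lattice with $\|\chi_{A(z)}\|\le\alpha$ and $\|\chi_{B(z)}\|\ge\beta$ for all $z$. Then $M_k:=(f_k-f_0)/(2\alpha)$ takes its values in $B_X$, and
\[ \inf_z\E_\eps\Big\|\sum_1^N\eps_kdM_k(z)\Big\|\ge2^{-h-1}\frac\beta\alpha. \]
\end{lemma}

\begin{pf}
By convexity $\|f_k(z)\|\le\alpha$. Scalars satisfy $\E_\eps|\sum\eps_kc_k|\ge\max|c_k|$, so Lemma \ref{diag} gives the coordinatewise estimate
\[ \E_\eps\Big|\sum_1^N\eps_kdf_k(z)\Big|\ge2^{-h}\chi_{B(z)}. \]
Take norms and move the average outside.
\end{pf}

We apply this to the lattice $Y=\K^\Gamma$ with the norm
\begin{equation}\label{Y}
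\|x\|_Y:=\max\Big\{\|x\|_\infty,\ \max_{z}\sum_{\gamma\in B(z)}|x(\gamma)|\Big\}.
\end{equation}

\begin{theorem}\label{lower}
Let $n,d$ be natural numbers with $m:=\min(n,\sqrt d)\ge3$. There are a Banach lattice $X$ with $\dim X\le d$ and a Walsh-Paley martingale $\{M_k\}_0^n$ with values in $B_X$ and $M_0=0$ such that
\[ \inf_\omega\E_\eps\Big\|\sum_1^n\eps_kdM_k(\omega)\Big\|\ge m\,e^{-C\psi(m)}. \]
In particular,
\[ m\,e^{-C\psi(m)}\le\sup_{\dim X\le d}\RUMD_n(X)\le\sup_{\dim X\le d}\UMD_n(X)\le2m. \]
\end{theorem}

\begin{pf}
For bounded $m$ take $X=\K$ and $M_n=\omega_1$, and enlarge $C$. For large $m$ choose $h,s$ by Lemma \ref{par} and let $X=Y$. Then $\dim X\le d$ and $N\le n$. By (\ref{cross}) we have $\|\chi_{A(z)}\|_Y\le D$, while $\|\chi_{B(z)}\|_Y=L$. Lemma \ref{mart} gives the lower bound $2^{-h-1}L/D\ge me^{-C\psi(m)}$. We keep the martingale constant after time $N$. The last inequality of the theorem is (\ref{triv}).
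\end{pf}

\noindent{\it Remark.} The estimate holds at every $\omega$, so it remains true when $L_2$ is replaced by any $L_p$ in the definition of $\RUMD_n$.

\section{Upper estimates for lattices}

We now show that lattices cannot attain the order $\sqrt d$. The first step is a reduction to bounded martingales. It uses a known stopping time argument (cf.\ Lacey \cite{La}). For a finite-dimensional space $X$ let
\[ b(X):=\sup\E\sum_1^n|\langle dM_k,dM'_k\rangle|, \]
where the supremum runs over all $n$ and all Walsh-Paley martingales $M$ and $M'$ with values in $B_X$ and $B_{X'}$. Orthogonality gives $b(\K)\le1$.

\begin{lemma}\label{stop}
Let $M:\Omega_n\to X$ and $M':\Omega_n\to X'$. Put $\varphi_k=\E(\|M\|\,|\cF_k)$ and $\varphi'_k=\E(\|M'\|\,|\cF_k)$. Then
\[ \E\sum_1^n|\langle dM_k,dM'_k\rangle|\le128\,b(X)\,\E\max_k\varphi_k\varphi'_k. \]
In particular, $\UMD(X)\le512\,b(X)$.
\end{lemma}

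\begin{pf}
Let $\sigma_0=0$. Let $\sigma_{i+1}$ be the first $k>\sigma_i$ with $\varphi_k>4\varphi_{\sigma_i}$ or $\varphi'_k>4\varphi'_{\sigma_i}$, and $\sigma_{i+1}=\infty$ if there is none. A non-negative Walsh-Paley martingale can at most double in one step. Hence $\|M_k\|\le8\varphi_{\sigma_i}$ and $\|M'_k\|\le8\varphi'_{\sigma_i}$ for $\sigma_i\le k\le\min(\sigma_{i+1},n)$. Applying the definition of $b(X)$ on each atom of $\cF_{\sigma_i}$ bounds the left-hand side by
\[ 64\,b(X)\sum_i\E\,\varphi_{\sigma_i}\varphi'_{\sigma_i}1_{\{\sigma_i<\infty\}}. \]
By the maximal inequality, $\Prob(\sigma_{i+1}=\infty|\cF_{\sigma_i})\ge1/2$. So we may replace the events $\{\sigma_i<\infty\}$ by the disjoint events $\{\sigma_i<\infty=\sigma_{i+1}\}$ at the cost of a factor $2$. This proves the first assertion. The second follows by duality from
\[ \E\Big\langle\sum_1^n\eps_kdM_k,M'\Big\rangle=\sum_1^n\eps_k\E\langle dM_k,dM'_k\rangle \]
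and Doob's $L_2$-inequality.
\end{pf}

Call a pair of Walsh-Paley martingales $\{F_k\}_0^n$, $\{G_k\}_0^n$ with values in $[0,1]^\Gamma$, where $\#\Gamma\le d$, {\it admissible} if
\begin{equation}\label{adm}
\sum_\gamma F_n(\omega)(\gamma)\,G_n(\omega')(\gamma)\le1\qquad\mbox{for all }\omega,\omega'\in\Omega_n.
\end{equation}
Averaging shows that also $\langle F_k,G_k\rangle\le1$ for each $k$. A pair stays admissible if we delete coordinates or restrict it to an atom of some $\cF_k$. For $0<\delta\le1$ we study the random number
\[ \nu_\delta:=\#\{\gamma:\ \max_kF_k(\gamma)G_k(\gamma)\ge\delta\}. \]

\begin{lemma}\label{small}
Every admissible pair satisfies $\E\nu_\delta\le(d/\delta)^{1/2}$.
\end{lemma}

\begin{pf}
The geometric mean is concave, so $(F_k(\gamma)G_k(\gamma))^{1/2}$ is a supermartingale. It reaches $\delta^{1/2}$ with probability at most $(F_0(\gamma)G_0(\gamma)/\delta)^{1/2}$. Sum over $\gamma$, and use the Cauchy-Schwarz inequality and $\langle F_0,G_0\rangle\le1$.
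\end{pf}

For $\delta$ not too small there is a much better estimate. It is modelled on the bound for the Littlestone dimension of a partial concept class in terms of its VC-dimension \cite{AHHM}. The additional difficulty is that the final values of a coordinate may be decided long after it has reached the level $\delta$.

\begin{lemma}\label{large}
Every admissible pair satisfies
\[ \E\nu_\delta\le\Big(\frac{C\log(2d)}\delta\Big)^{C\log(2/\delta)}. \]
\end{lemma}

\begin{pf}
Put $\eta=1/18$ and
\[ R=\Big\lceil\frac{8\log(2/\delta)}{\eta^2}\Big\rceil,\quad
\kappa=\Big\lceil\frac9{\delta^2}\Big\rceil,\quad
V=\Big\lceil\frac{\kappa\log(d+1)}{\eta^2\delta^2}\Big\rceil,\quad
W=2\kappa V,\quad J=W^R. \]
We claim that every admissible pair satisfies
\begin{equation}\label{claim}
\Prob(\nu_\delta\ge J)\le1-\eta.
\end{equation}

The claim implies the lemma. Indeed, let $J'=J+1/\delta$. At any one time at most $1/\delta$ coordinates reach the level $\delta$. Stop when at least $iJ'$ coordinates have reached it, delete them, and apply (\ref{claim}) on the current atom. This gives
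\[ \Prob(\nu_\delta\ge(i+1)J')\le(1-\eta)\,\Prob(\nu_\delta\ge iJ'). \]
Hence $\E\nu_\delta\le J'/\eta$, which is of the required size.

Assume that (\ref{claim}) fails. List the coordinates $\gamma_1,\gamma_2,\dots$ in the order in which $F_k(\gamma)G_k(\gamma)$ first reaches $\delta$, breaking ties by a fixed order. Let $\tau_1\le\tau_2\le\dots$ be the corresponding times. For $\nu_\delta<j\le J$ put $\gamma_j=*$ and $\tau_j=n$. The $\tau_j$ are stopping times, and $\gamma_j$ is measurable with respect to $\cG_j:=\cF_{\tau_j}$. Let $\cG_0$ be trivial. Define
\[ \alpha_j:=\frac{F_n(\gamma_j)}{F_{\tau_j}(\gamma_j)},\qquad
\beta_j:=\frac{G_n(\gamma_j)}{G_{\tau_j}(\gamma_j)} \]
if $\gamma_j\ne*$, and $\alpha_j=\beta_j=1$ otherwise. Since $F,G\le1$, both denominators are at least $\delta$. Thus $\alpha_j$ and $\beta_j$ take values in $[0,1/\delta]$ and have conditional mean $1$ given $\cG_j$. Moreover,
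\begin{equation}\label{dom}
F_n(\gamma_j)\ge\delta\alpha_j\quad\mbox{and}\quad G_n(\gamma_j)\ge\delta\beta_j\qquad\mbox{if }\gamma_j\ne*.
\end{equation}

\medskip\noindent{\it Step 1: a scale at which little is decided.}
For $0\le i\le R$ let $j_i$ be the least multiple of $W^i$ with $j_i\ge j$. Put $\alpha_{j,i}=\E(\alpha_j|\cG_{j_i})$, define $\beta_{j,i}$ in the same way, and let
\[ e_i(j):=\E|\alpha_{j,i}-\alpha_{j,i-1}|+\E|\beta_{j,i}-\beta_{j,i-1}|. \]
Lemma \ref{ent}(1) gives $\sum_{i=1}^Re_i(j)\le2(2R\log(1/\delta))^{1/2}\le\eta R$ for every $j$. Hence we can fix an $i$, and an interval between two consecutive multiples of $W^i$, on which the average of $e_i(j)$ is at most $\eta$.

Divide this interval into $W$ blocks $(t_{r-1},t_r]$, $r=1,\dots,W$, of length $W^{i-1}$, and write $\cH_r=\cG_{t_r}$. If $j$ lies in block $r$, then $j_{i-1}=t_r$ and $j_i=t_W$. At least $W/2=\kappa V$ blocks contain an index $j$ with $e_i(j)\le2\eta$. We take $\kappa V$ such blocks and split them, in their natural order, into $\kappa$ groups of $V$ blocks.

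\medskip\noindent{\it Step 2: selection of coordinates.}
For $l=\kappa,\kappa-1,\dots,1$ in turn, we choose a block $r_l$ in the $l$-th group and an index $j(l)$ in that block with $e_i(j(l))\le2\eta$. Write $U_l=\gamma_{j(l)}$ and $U_{>l}=(U_{l+1},\dots,U_\kappa)$.

When $r_l$ is to be chosen, $U_{>l}$ is already defined. The numbers $\Ent(U_{>l}|\cH_r)$ decrease in $r$ and lie in $[0,\kappa\log(d+1)]$. Among the $V$ blocks of the group we can therefore choose $r_l$ with
\begin{equation}\label{leak}
\Ent(U_{>l}|\cH_{r_l-1})-\Ent(U_{>l}|\cH_{r_l})\le\eta^2\delta^2.
\end{equation}

\medskip\noindent{\it Step 3: conditioning on the selected coordinates.}
Let $U=(U_1,\dots,U_\kappa)$, and put
\[ \bar\alpha_l=\E(\alpha_{j(l)}|U),\qquad\bar\beta_l=\E(\beta_{j(l)}|U). \]
Fix $l$ and write $j=j(l)$, $r=r_l$. We have $\cH_{r-1}\subset\cG_j\subset\cH_r$, so (\ref{leak}) remains true with $\cG_j$ in place of $\cH_{r-1}$. The function $\alpha_{j,i-1}$ is $\cH_r$-measurable and has conditional mean $1$ given $\cG_j$. Lemma \ref{ent}(2) yields
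\[ \E\big|\E(\alpha_{j,i-1}|\cG_j,U_{>l})-1\big|\le\eta. \]
Since $U_1,\dots,U_l$ are $\cG_j$-measurable, it follows that $\E|\E(\alpha_{j,i-1}|U)-1|\le\eta$. Since $U$ is $\cH_W$-measurable, $\bar\alpha_l=\E(\alpha_{j,i}|U)$. The same holds for $\beta$, and we arrive at
\[ \E\big(|\bar\alpha_l-1|+|\bar\beta_l-1|\big)\le2\eta+e_i(j)\le4\eta. \]
So $\bar\alpha_l\bar\beta_l\ge1/4$ with probability at least $1-8\eta$.

Let $\mathcal A$ be the event that no $U_l$ equals $*$. As (\ref{claim}) fails, $\Prob(\mathcal A)>1-\eta$. Therefore
\[ \E\,1_{\mathcal A}\sum_{l=1}^\kappa\bar\alpha_l\bar\beta_l\ge\frac\kappa4(1-9\eta)=\frac\kappa8>\frac1{\delta^2}. \]
On the other hand, on an atom of $\sigma(U)$ contained in $\mathcal A$ the $U_l$ are fixed distinct coordinates. For $\omega,\omega'$ in this atom, (\ref{adm}) and (\ref{dom}) give
\[ \delta^2\sum_l\alpha_{j(l)}(\omega)\,\beta_{j(l)}(\omega')\le1. \]
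Averaging independently over $\omega$ and $\omega'$ shows that $\sum_l\bar\alpha_l\bar\beta_l\le\delta^{-2}$ on $\mathcal A$. This contradiction proves (\ref{claim}).
\end{pf}

The three lemmas combine to

\begin{theorem}\label{upper}
Every Banach lattice $X$ of dimension at most $d$ satisfies
\[ \UMD(X)\le C\sqrt d\,\exp\big(-c\sqrt{\log d}\,\big). \]
\end{theorem}

\begin{pf}
By Lemma \ref{stop} it suffices to estimate $b(X)$. Let $M$ and $M'$ take values in $B_X$ and $B_{X'}$, and put $F_k=\E(|M|\,|\cF_k)$ and $G_k=\E(|M'|\,|\cF_k)$. Then (\ref{adm}) holds. Delete the coordinates in which $F$ vanishes identically. In each other coordinate divide $F$, and multiply $G$, by $\max_\omega F_n(\omega)(\gamma)$. This does not change the products, and by (\ref{adm}) it makes the pair admissible.

We apply the scalar case of Lemma \ref{stop} in each coordinate, and then Lemma \ref{small}. For any $0<\delta_0\le1$ this gives
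\begin{align*}
\E\sum_1^n|\langle dM_k,dM'_k\rangle|
&\le128\,\E\sum_\gamma\max_kF_k(\gamma)G_k(\gamma)\\
&=128\int_0^1\E\nu_\delta\,d\delta\ \le\ 128\big(2\sqrt{d\delta_0}+\E\nu_{\delta_0}\big).
\end{align*}
Take $\delta_0=\exp(-c_0\sqrt{\log d})$. If the absolute constant $c_0>0$ is small enough, Lemma \ref{large} gives $\E\nu_{\delta_0}\le d^{1/4}$ for all large $d$. The remaining $d$ are covered by (\ref{triv}).
\end{pf}

Together with Theorem \ref{lower} we obtain

\begin{cor}\label{both}
Let $d\ge9$ and $n\ge\sqrt d$. With the suprema taken over all Banach lattices of dimension at most $d$,
\[ \sqrt d\,e^{-C\sqrt{\log d\,\log\log d}}\le\sup_X\RUMD_n(X)\le\sup_X\UMD(X)\le C\sqrt d\,e^{-c\sqrt{\log d}}. \]
\end{cor}

\noindent{\it Remark.} Two questions remain open here. We do not know whether the factor $\log\log d$ is needed. Nor do we know whether Theorem \ref{upper} holds without the lattice structure. For general spaces the exponent is $1/2$ by Theorem \ref{lower}, but we cannot exclude the exact order $\sqrt d$.

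\section{Convexity and concavity}

In this section $p$-convexity and $q$-concavity (see \cite{L-T}) are meant with constant one. We fix $1<p<q<\infty$ and put
\[ \theta:=\frac1p-\frac1q,\qquad r:=q(1-\theta)\in(1,\infty). \]
For lattices $X_0,X_1$ on the same finite set and $0<t<1$, the Calder\'on product $X_0^tX_1^{1-t}$ has the norm
\[ \|x\|=\inf\big\{\|x_0\|_{X_0}^t\|x_1\|_{X_1}^{1-t}:\ |x|\le|x_0|^t|x_1|^{1-t}\big\}. \]
We use the following facts, all of which hold isometrically. Such products are associative, and $\ell_1^t\ell_\infty^{1-t}=\ell_{1/t}$. The dual of a product is the product of the duals \cite{Lo}. Over the complex field, $X_0^tX_1^{1-t}=[X_1,X_0]_t$ \cite{C}. A lattice is $p$-convex if and only if it has the form $Z^{1/p}\ell_\infty^{1-1/p}$ for a lattice $Z$, its $p$-concavification. It is $q$-concave if and only if its dual is $q'$-convex.

The next lemma is a form of Pisier's extrapolation theorem \cite{P}. We include the short argument.

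\begin{lemma}\label{fact}
A finite-dimensional lattice $X$ is $p$-convex and $q$-concave if and only if $X=X_0^\theta\ell_r^{1-\theta}$ for some lattice $X_0$.
\end{lemma}

\begin{pf}
Note that $X_0^\theta\ell_r^{1-\theta}=X_0^\theta\ell_1^{1/q}\ell_\infty^{1-1/p}$. This space is $p$-convex. Its dual $(X_0')^\theta\ell_1^{1-1/p}\ell_\infty^{1/q}$ is $q'$-convex.

Conversely, write $X=Z^{1/p}\ell_\infty^{1-1/p}$. Then $Z$ is $(q/p)$-concave, so $Z'=Z_0^{1-p/q}\ell_\infty^{p/q}$ for some lattice $Z_0$. Hence $Z=(Z_0')^{1-p/q}\ell_1^{p/q}$, and $X_0=Z_0'$ has the required property.
\end{pf}

\begin{theorem}\label{pq}
Let $m=\min(n,\sqrt d)\ge3$. With the suprema taken over all $p$-convex and $q$-concave lattices of dimension at most $d$,
\[ m^{\frac1p-\frac1q}\,e^{-C\psi(m)}\le\sup_X\RUMD_n(X)\le\sup_X\UMD_n(X)\le C_{pq}\,m^{\frac1p-\frac1q}, \]
where $C_{pq}$ depends only on $p$ and $q$.
\end{theorem}

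\begin{pf}
For the upper estimate we may complexify and write $X=X_0^\theta\ell_r^{1-\theta}$. The operator $M\mapsto\sum_1^n\eps_kdM_k$ has norm at most $2m$ on $L_2^{X_0}$. Its norm on $L_2^{\ell_r}$ is bounded in terms of $r$ alone, because $\ell_r$ is a UMD-space. Complex interpolation gives the assertion.

For the lower estimate we may assume that $m$ is large. Choose $h,s$ by Lemma \ref{par}, and let $X=Y^\theta\ell_r^{1-\theta}$ with $Y$ from (\ref{Y}). Then
\[ \|\chi_{A(z)}\|_X\le D^\theta L^{(1-\theta)/r}. \]
If $\chi_{B(z)}\le|x_0|^\theta|x_1|^{1-\theta}$, then H\"older's inequality gives
\[ L\le\Big(\sum_{B(z)}|x_0|\Big)^\theta\Big(\sum_{B(z)}|x_1|\Big)^{1-\theta}
\le\|x_0\|_Y^\theta\,\|x_1\|_r^{1-\theta}\,L^{(1-\theta)(1-1/r)}. \]
Hence $\|\chi_{B(z)}\|_X\ge L^\theta L^{(1-\theta)/r}$. Lemma \ref{mart} now yields
\[ \RUMD_n(X)\ge2^{-h-1}(L/D)^\theta\ge m^\theta e^{-C\psi(m)}. \]
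\end{pf}

\section{The Hilbert transform}

Here the scalars are complex, and $\hbar(X)$ is the norm of the periodic Hilbert transform on $L_2^X[0,1)$. The general comparison of $\hbar(X)$ with $\UMD(X)$ loses a square, and by \cite{L-N} this loss is unavoidable. We therefore work directly with conditional expectations, using a variant of Bourgain's transference argument \cite{B1}.

\begin{lemma}\label{transfer}
Let $X=\mathbb C^\Gamma$ be a lattice, $f:\Omega_N\to X$ and $\tau:\Gamma\to\{0,\dots,N\}$. Define $g(\omega)(\gamma):=f_{\tau(\gamma)}(\omega)(\gamma)$. Then $\|g\|_{L_2^X}\le3\,\hbar(X)\|f\|_{L_2^X}$.
\end{lemma}

\begin{pf}
Let $\rho_1,\rho_2,\dots$ be the Rademacher functions and let $K$ be an even integer. For a function $\phi$ on $\Omega_N$ put $\phi^K=\phi(\rho_K,\rho_{2K},\dots,\rho_{NK})$. This function has the same distribution as $\phi$. Let $S_\mu$ denote the $\mu$-th Fourier partial sum operator, and set $\mu(\gamma)=2^{K\tau(\gamma)+K/2}$.

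Fix $\gamma$ and write $\tau=\tau(\gamma)$, $\mu=\mu(\gamma)$. The bounded function $g(\gamma)^K$ is constant on dyadic intervals of length $2^{-K\tau}$. Hence, as $K\to\infty$,
\[ \|g(\gamma)^K-S_\mu g(\gamma)^K\|_2^2=O(2^{K\tau}/\mu)\to0. \]
The function $(f(\gamma)-g(\gamma))^K$ has mean zero on dyadic intervals of length $2^{1-K(\tau+1)}$. Testing it against trigonometric polynomials of degree $\mu$, and using the inequalities of Poincar\'e and Bernstein, we get
\[ \|S_\mu(f(\gamma)-g(\gamma))^K\|_2=O(\mu\,2^{-K(\tau+1)})\to0. \]
So the norm of $(S_{\mu(\gamma)}f(\gamma)^K)_{\gamma\in\Gamma}$ in $L_2^X$ tends to $\|g\|_{L_2^X}$.

Let $\mathcal R$ be the Riesz projection onto the non-negative frequencies, and let $e_\mu$ be multiplication by $e^{2\pi i\mu t}$. Then
\[ S_\mu=e_{-\mu}\mathcal Re_\mu-e_{\mu+1}\mathcal Re_{-\mu-1}. \]
Modulating each coordinate separately is an isometry of $L_2^X$. Thus the operator $(S_{\mu(\gamma)})_{\gamma\in\Gamma}$ has norm at most $2\|\mathcal R\|\le2+\hbar(X)\le3\hbar(X)$.
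\end{pf}

\begin{theorem}\label{hilb}
Let $d\ge9$. Then
\[ \sqrt d\,e^{-C\psi(d)}\le\sup_{\dim X\le d}\hbar(X)\le\sqrt d, \]
and the lower bound holds for a lattice. For $1<p<q<\infty$, the supremum over the $p$-convex and $q$-concave lattices of dimension at most $d$ satisfies
\[ d^{\frac12(\frac1p-\frac1q)}\,e^{-C\psi(d)}\le\sup_X\hbar(X)\le C_{pq}\,d^{\frac12(\frac1p-\frac1q)}. \]
\end{theorem}

\begin{pf}
The upper estimates follow from John's theorem and from the interpolation argument of Theorem \ref{pq}.

For the lower estimates we may assume that $d$ is large. Take the lattices of Theorems \ref{lower} and \ref{pq} with $m=\sqrt d$, the function $f(z)=\chi_{A(z)}$, and $\tau(\gamma)=k(\gamma)-1$. By Lemma \ref{diag} we have $g(z)\ge2^{-h}\chi_{B(z)}$. Lemma \ref{transfer} gives $3\hbar(X)\ge2^{-h}L/D$ in the first case and $3\hbar(X)\ge2^{-h}(L/D)^\theta$ in the second. It remains to apply Lemma \ref{par}.
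\end{pf}

\noindent{\it Remark.} Since $|g|\le\max_k|f_k|$ in each coordinate, the same lower estimates hold for the lattice maximal operator $f\mapsto\max_k|f_k|$ on $L_2^X$.

\end{document}
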